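\documentclass{amsart}
\usepackage[left=3.5cm, right=3.5cm]{geometry}
\usepackage{amsmath, amsthm, amsfonts, amssymb, enumitem, hyperref}

\title[Power law lower bounds on non-random fluctuations]{Power law lower bounds on non-random fluctuations in planar first passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}

\begin{document}

\begin{abstract}
We prove that, up to logarithmic factors, the non-random fluctuation $\E T(0,x)-\mu(x)$ of first passage percolation on $\Z^2$ is at least $|x|^{1/4}$ for every $x$, and at least $|x|^{1/3}$ in almost every direction. The exponent $1/3$ is the conjectured one. We only assume that the edge weight distribution has mass less than $1/2$ at the bottom of its support. So all continuous distributions are covered, with no condition on moments or on the limit shape. This improves the $\sqrt{\log |x|}$ bound of Ha{\ss}ler.

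The proof lets two sources compete and then translates the territory of one of them in a way that preserves the law of the weights.
\end{abstract}

\maketitle

\section{Introduction}

First passage percolation (FPP) goes back to Hammersley and Welsh \cite{hamwelsh}. The edges $e$ of $\Z^2$ carry independent weights $\omega_e$ with a common law $\nu$ on $[0,\infty)$. The \emph{passage time} $T(p)$ of a path $p$ is its total weight, and $T(x,y)$ is the infimum of $T(p)$ over paths from $x$ to $y$. We suppose that the minimum of four independent weights has finite mean. This costs nothing, since otherwise $\E T(0,x)=\infty$ for all $x\ne0$. Then $T(0,kx)/k$ converges to the time constant $\mu(x)=\inf_k \E T(0,kx)/k$. If $\nu(\{0\})<1/2$, then $\mu$ extends to a norm on $\R^2$, whose unit ball is the limit shape \cite{coxdurrett,kesten}.

The error in this law of large numbers has a random and a non-random part:
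\[
T(0,x)-\mu(x)=\bigl(T(0,x)-\E T(0,x)\bigr)+D(x),\qquad D(x):=\E T(0,x)-\mu(x)\ge0 .
\]
KPZ universality predicts the order $|x|^{1/3}$ for both parts. For the random part, the classical lower bound is $\sqrt{\log|x|}$ \cite{newmanpiza,damronlb}. For the non-random part, Alexander \cite{alexander} proved $D(x)\le C|x|^{1/2}\log|x|$ under an exponential moment assumption. Auffinger, Damron and Hanson \cite{adh} compared the exponents of the two parts. Nakajima \cite{nakajima} showed that $D$ is bounded away from zero and, under a local assumption on the limit shape, that it diverges. Ha{\ss}ler \cite{hassler} proved $D(x)\ge c\sqrt{\log|x|}$ for all $x$. His theorem requires $\nu$ to be absolutely continuous. It also requires either an exponential moment and a limit shape that is not a polygon with at most $40$ sides, or a narrow support. These conditions come from the midpoint estimate of Dembin, Elboim and Peled \cite{BKS}.

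Recently, strict convexity and differentiability of the limit shape have been announced for exponential weights \cite{openai}. Spece \cite{spece1,spece2} reports on several unrefereed drafts. Two of them propose variance bounds of order $|x|^{2/3}$ for rotationally invariant random metrics. A third, on fluctuations and curvature, asserts that the lattice limit shape has positive curvature for a class of laws with an exponential moment. We know these drafts only through his descriptions and use no result from them. The third may overlap with our theorem for such laws.

\subsection{Main result}

Let $a=\inf\operatorname{supp}\nu$. Our only assumption is
\begin{equation}
\nu(\{a\})<1/2. \tag{A}\label{A}
\end{equation}
It holds for every continuous law, and in particular for all laws treated in \cite{hassler}. The constant $1/2$ cannot be raised: if $\nu(\{0\})=\nu(\{1\})=1/2$, then $\mu=0$ and $\E T(0,x)=O(\log|x|)$ \cite{ccd}.

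\begin{maintheorem}
Let $\nu$ satisfy \eqref{A}. There are constants $c,C>0$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For all $x\in\Z^2\setminus\{0\}$,
\[
\E T(0,x)-\mu(x)\ge c\,\frac{|x|^{1/4}}{(\log 2|x|)^{C}} .
\]
\item The bound
\[
\E T(0,x)-\mu(x)\ge \frac{|x|^{1/3}}{(\log |x|)^{C}}
\]
holds on a subset of $\Z^2$ of density one. For almost every unit vector $\theta$, it holds at $x=\lfloor r\theta\rfloor$ for all sufficiently large $r$.
\item Let $n$ be large and $U\ge1$. The directions of all $x$ with $n/2\le|x|\le n$ and $D(x)\le U$ can be covered by $n^{1/3}(\log n)^C$ arcs, each of length $U^2n^{-1}(\log n)^C$.
\end{enumerate}
\end{maintheorem}

Part (c) also shows that for $\alpha<1/3$, the directions along which $D(x)\le|x|^\alpha$ infinitely often have Hausdorff dimension at most $1/(3-6\alpha)<1$.

\subsection{Idea of the proof}
As in \cite{adh,nakajima,hassler}, we use that no way of travelling beats the time constant on average. Suppose we can reach two points at distance $r$ from each other, each with mean excess time about $D$. We may continue from the better one. If the onward passage times differ by $\sqrt r$, this choice gains $\sqrt r$, and so $D$ is at least $\sqrt r$. A change of measure in the spirit of \cite{akn,wehr,newmanpiza,BKS} shows that $r\approx|x|^{1/2}$ is always available. Convexity of $\mu$ allows $r\approx|x|^{2/3}$ in most directions.

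It remains to show that the onward times do differ by $\sqrt r$. Let the two points compete for the vertices of the lattice. The owner of an edge is known before its weight is inspected. Hence we may translate the territory of one competitor, fill the gap with new weights, and obtain an i.i.d.\ environment again. We learned this device, a competition with a head start combined with a predictable reassignment of weights, from \cite{localjumps}, where it is used in a directed model. Two sources also figure in one of the drafts described in \cite{spece1}. In the undirected model the territories have overhangs, which collide under translation. To control them without any knowledge of the limit shape, we first prove the matching upper bound $\sqrt r$.

\subsection{Outlook}
The statement one would like is $D(x)\ge c|x|^{1/3}$ for every $x$, and we do not prove it. First, we lose logarithms, because overhangs are excluded by a union bound. Second, we cannot rule out exceptional directions, for instance directions of infinite curvature, in which the exponent lies in $[1/4,1/3)$. Laws with $a>0$ whose atom at $a$ has mass between $1/2$ and the oriented percolation threshold are not treated either. Planarity is essential in Lemma~\ref{Lem:lower}, so the proof does not extend to higher dimensions.

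\subsection{Notation}\leavevmode

$|x|$, $|p|$: the $\ell_1$ norm of $x$, and the number of edges of a path $p$. Optimal paths are taken to be self-avoiding, and are selected by a translation invariant rule when there are several.

$c,C$: positive constants that depend only on $\nu$ and may change from line to line.

$n,\ell,L$: $n$ is a large integer and $\ell=\log n$. The letter $L$ stands for a power $\ell^C$ that may change from line to line, while $L_0,L_1,L_2$ are fixed powers.

\emph{Negligible}: $O(n^{-K})$ for every $K$, uniformly in the other parameters. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We take union bounds over polynomially many such events without comment.

\emph{Slow, fast}: by \eqref{A} we can fix $\delta>0$ with $\nu([a,a+3\delta])<1/2$. An edge is slow if $\omega_e>a+3\delta$ and fast if $\omega_e\le a+\delta$. Both types have positive probability.

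\section{Some auxiliary results}

An edge is slow with probability greater than $1/2$. So Kesten's estimate \cite[Proposition~5.8]{kesten}, applied to the indicators of slow edges, gives for every vertex $u$ and every $k\ge1$
\begin{equation}\label{eq:slow}
\Prob\left(\begin{array}{c}\text{some self-avoiding path $p$ from $u$ with $|p|\ge k$}\\ \text{has fewer than $c|p|$ slow edges}\end{array}\right)\le Ce^{-ck}.
\end{equation}
The first lemma removes the need for moment assumptions. It uses circuits of light edges, as in \cite{coxdurrett}.

\begin{lemma}[truncation]\label{Lem:trunc}
Let $T_b$ and $\mu_b$ be defined from the weights $\min(\omega_e,b)$. For large $b$ and all $x$, we have $0\le\mu(x)-\mu_b(x)\le Ce^{-c\sqrt b}|x|$.
\end{lemma}
\begin{proof}
Fix a large constant $\kappa$. Let $r_e$ be the least integer $r$ such that, within distance $r$ of $e$, a circuit of edges of weight at most $\kappa$ surrounds $e$. Such a circuit has total weight at most $Cr_e^2$. By the Peierls argument, $\Prob(r_e\ge r)\le Ce^{-cr}$.

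Let $x\in\Z^2$ and let $\gamma$ be a $T_b$-geodesic from $0$ to $kx$. By \eqref{eq:slow}, $|\gamma|\le Ck|x|$ with probability tending to one as $k\to\infty$. By Borel--Cantelli, the total weight of the edges $e$ within distance $r_e+1$ of $0$ or $kx$ is tight in $k$. Let $e$ be any other edge of $\gamma$ with $\omega_e>b$. Then $\gamma$ meets the circuit of $e$ both before and after $e$, so optimality gives $b\le Cr_e^2$. Rerouting along these circuits, one after the other, we get
\[
T(0,kx)\le T_b(0,kx)+C\sum_{r\ge c\sqrt b}r^2\,\#\{e\in\gamma:r_e=r\}+(\text{tight}).
\]
For i.i.d.\ Bernoulli$(q)$ variables, the maximal sum along a self-avoiding path from $0$ with at most $j$ edges has mean at most $Cj\sqrt q$ \cite{martin}. The edges split into $Cr^2$ classes, in each of which the events $\{r_e=r\}$ are independent. So the maximum of the middle term over all such paths with $j=Ck|x|$ has mean at most $Ck|x|\sum_{r\ge c\sqrt b}r^4e^{-cr}$. Apply Markov's inequality, divide by $k$ and let $k\to\infty$.
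\end{proof}

\emph{From now on the weights are truncated at $b=\ell^5$, and $T,\mu,D$ refer to the truncated weights.} By Lemma~\ref{Lem:trunc}, truncation increases $D(x)$ by at most $1$ for $|x|\le n$. No constant below depends on $b$.

Call $\rho\in\R^2$ \emph{admissible} if $\rho_1\ge\rho_2\ge0$ and $\rho\cdot y\le\mu(y)$ for all $y$. Every $x$ with $x_1\ge x_2\ge0$ has an admissible $\rho$ with $\rho\cdot x=\mu(x)$: take any supporting functional at $x$ and sort the absolute values of its coordinates. Fix an admissible $\rho$. All estimates will be uniform in $\rho$. The \emph{reward} of a path $p$ from $u$ to $v$ is
\[
R(p)=\rho\cdot(v-u)-T(p).
\]
It is additive under concatenation, and each edge contributes between $-Cb$ and $C$.

Put $z=e_2$ if $\rho_2\le\rho_1/2$, and $z=e_2-e_1$ otherwise. Since $\mu(e_2)\ge\rho_1$ and $\mu(e_2-e_1)\ge\rho_1+\rho_2$, in both cases
\begin{equation}\label{eq:z}
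|\rho\cdot z|\le\mu(z)/2 .
\end{equation}
Write vertices as $u=[t,j]:=te_1+jz$. We call $\lambda(u)=t$ the \emph{level} and $j=u_2$ the \emph{height} of $u$. Each changes by at most one along an edge. The \emph{strip} $S(t,t')$ consists of the edges whose midpoint has level strictly between $t$ and $t'$. Strips are invariant under translation by $z$, and consecutive strips share no edge. If $t'-t\ge2$, any two vertices $u,v$ of the strip are joined in it by at most $|u-v|+2$ edges. Define
\[
\Phi_{t,N}(j)=\max\{R(p):\ p\text{ is a path in $S(t,N)$ from $[t,j]$ to level $N$}\},
\]
with $\Phi_{N,N}=0$. A maximizing path is called a \emph{ray}. We write $\Phi_N=\Phi_{0,N}$ and $\psi(N)=\E\Phi_N(0)$. By concatenation,
\begin{equation}\label{eq:concat}
\Phi_N(i)\ge R(p)+\Phi_{t,N}(j)\qquad\text{for every path $p$ in $S(0,N)$ from $[0,i]$ to $[t,j]$.}
\end{equation}
The next lemma shows in particular that rays exist.

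\begin{lemma}[long paths lose reward]\label{Lem:long}
Let $u$ be a vertex and $k\ge1$. Outside an event of probability $Ce^{-ck}$, every self-avoiding path $p$ from $u$ to any vertex $v$ with $|p|\ge k$ satisfies $R(p)\le C|\lambda(v)-\lambda(u)|-c|p|$.
\end{lemma}
\begin{proof}
For a fixed bounded law and every $\eps>0$, the probability that $T(0,y)<\mu(y)-\eps j$ is exponentially small in $j$, uniformly over $|y|\le j$ \cite[Theorem~3]{ahlberg}. Apply this to the weights truncated at a large constant. By Lemma~\ref{Lem:trunc} and a union bound, we may assume that $T(p)\ge0.9\mu(v-u)-\eps|p|$ for all paths in question. By \eqref{eq:z}, $\rho\cdot y\le\mu(y)/2+C|\lambda(y)|$ for all $y$. Hence $R(p)\le C|\lambda(v-u)|-\frac49T(p)+\eps|p|$. By \eqref{eq:slow} we may also assume that $T(p)\ge c|p|$. Now take $\eps$ small.
\end{proof}

Let $\cG$ be the event that the conclusions of \eqref{eq:slow} and Lemma~\ref{Lem:long} hold with $k=\lceil\ell^3\rceil$ for all $|u|\le n^{20}$. Then $\Prob(\cG^c)\le e^{-c\ell^3}$. On $\cG$, every self-avoiding path $p$ from such a vertex $u$ to a vertex $v$ satisfies
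\begin{equation}\label{eq:long}
R(p)\le C|\lambda(v)-\lambda(u)|-c|p|+L .
\end{equation}
In particular, rays in $S(0,N)$ have at most $LN$ edges. We only use $N\le n^8$ and starting points within distance $n^{10}$ of the origin, so on $\cG$ the optimal paths below stay in the region $|u|\le n^{20}$. Their rewards and lengths have $L^2$ norm at most a fixed power of $n$. Events of negligible probability therefore make a negligible contribution to their expectations.

We also note that
\begin{equation}\label{eq:psi}
-LN\le\psi(N)\le0 .
\end{equation}
The lower bound comes from a straight path. For the upper bound, concatenate rays in the strips $S((i-1)N,iN)$, $1\le i\le k$, each starting where the previous one ends. Their rewards and displacements are i.i.d. So the total reward is $k\psi(N)+o(k)$, and the endpoint $v$ satisfies $kN\le|v|=O(k)$. The total reward is also at most $\mu(v)-T(0,v)$, which is $o(k)$ by the shape theorem \cite{coxdurrett}.

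\medskip
We now describe the \emph{exploration}. In a connected subgraph, fix sources $o_1,\dots,o_k$ with starting times $t_1,\dots,t_k$. The arrival time at $u$ is $\tau(u)=\min_i(t_i+T(o_i,u))$, with $T$ computed in the subgraph. The \emph{colour} of $u$ is the least $i$ that attains the minimum. The \emph{key} of $u$ is the pair (arrival time, colour), and keys are ordered lexicographically. Dijkstra's algorithm visits the vertices in order of their keys. When it visits $u$, it reads the weights of the unread edges at $u$ one at a time, and we give these edges the colour of $u$. The algorithm builds a forest. The forest path to a vertex $u$ of colour $i$ starts at $o_i$ and realizes $\tau(u)$, and all its vertices and edges have colour $i$. The next edge to be read, and its colour, are determined by the weights read so far.

\begin{lemma}[moving weights]\label{Lem:move}
Suppose that just before an edge $e$ is read we may choose a destination edge $e'$, as a function of the weights read so far, and that no destination is used twice. In that case we \emph{copy} $e$ by setting $\omega'_{e'}=\omega_e$. All remaining edges are called \emph{fresh} and receive independent weights, independent of $\omega$, with the law of $\omega_e$. Then $\omega'$ has the same law as $\omega$.
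\end{lemma}
\begin{proof}
Fix a finite set of edges $e'$ and bounded functions $f_{e'}$. After each reading, multiply the values $f_{e'}(\omega'_{e'})$ over the edges already used as destinations and the means $\E f_{e'}(\omega_{e'})$ over the others. These products form a bounded martingale with limit $\E[\prod f_{e'}(\omega'_{e'})\mid\omega]$. Hence $\E\prod f_{e'}(\omega'_{e'})=\prod\E f_{e'}(\omega_{e'})$.
\end{proof}

We apply this to a race between two sources in $S(0,N)$, $N\ge2$. Put
\[
\Delta_r=\Phi_N(r)-\Phi_N(0),\qquad G_r(s)=\E(\Delta_r-s)_+ .
\]
Note that $\E\Delta_r=0$ and $|\Delta_r|\le Cbr$. A red source $o=[0,0]$ starts at time $-s$, and a blue source $o'=[0,r]$ starts at time $\rho\cdot o'$. The \emph{value} of a path from a source is its reward, plus $s$ if the source is red. The forest path to $u$ then has value $\rho\cdot u-\tau(u)$. The best value at level $N$ is
\[
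M=\max\{\Phi_N(0)+s,\Phi_N(r)\},\qquad\text{and}\qquad \E M=\psi(N)+s+G_r(s).
\]
It is attained by a forest path, the \emph{winning path}, which is a ray.

To \emph{shift blue by $kz$} means the following. A red edge $e$, if copied, has destination $e$. A blue edge $e$, if copied, has destination $e+kz$. Let $M'$ be the best value in $\omega'$ for the sources $o$ and $o'+kz$. By Lemma~\ref{Lem:move},
\begin{equation}\label{eq:compare}
\E M'-\E M=G_{r+k}(s)-G_r(s).
\end{equation}
If all edges of the winning path are copied, then $M'\ge M$. Moving the sources closer together gives an upper bound on $\Delta_r$.

\begin{lemma}[increments are at most diffusive]\label{Lem:upper}
Let $0\le N\le n^8$ and $1\le r\le n^9$. Then w.o.p.\ $|\Delta_r|\le L\sqrt r$.
\end{lemma}
\begin{proof}
For $N\le1$ this follows from \eqref{eq:long}, so let $N\ge2$. We first show that for some $L_0$ and all $s$,
\begin{equation}\label{eq:onestep}
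G_r(s)-G_{r-1}(s)\le L_0\,\Prob(|\Delta_r-s|\le L_0)+e^{-c\ell^3}1_{\{|s|\le n^{10}\}} .
\end{equation}
For $|s|>n^{10}$ the left side vanishes, so let $|s|\le n^{10}$. Suppose that the red source is visited first. Otherwise exchange the roles of the colours and shift red by $z$.

Shift blue by $-z$, with the following rule, where $m=\lceil b\ell\rceil$. A red edge is copied whenever its destination is free. A blue edge read at a vertex $v$ is copied if and only if no red vertex visited so far is within distance $m$ of $v$. Its destination is then free.

On $\cG$, every red edge read at a vertex $u$ with $|u|\le n^{20}$ is copied. Indeed, suppose that its destination was taken by a blue edge read at $v$. Then $|u-v|\le3$, so $\tau(u)\le\tau(v)+5b$. Let $w$ be the first vertex on the forest path to $u$ that was visited after $v$. The parent of $w$ was visited before $v$, so it is at distance more than $m$ from $v$. The forest path from $w$ to $u$ thus has at least $m-4$ edges, and its passage time is $\tau(u)-\tau(w)\le5b$. This contradicts the lower bound on the number of its slow edges.

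So on $\cG$ we have $M'\ge M$, unless the winning path $\gamma$ is blue and has an edge that is not copied. In that case let $v$ be the vertex at which the last such edge was read. There is a red vertex $u$ with $|u-v|\le m$ and $\tau(u)\le\tau(v)$. In $\omega'$, follow the red forest path to $u$, walk at most $Cm$ steps to the copy of the rest of $\gamma$, and follow that copy. This gives $M'\ge M-Cbm$. The same construction in $\omega$ gives $\Phi_N(0)+s\ge M-Cbm$, while $M=\Phi_N(r)$. Hence $|\Delta_r-s|\le Cbm$. Together with \eqref{eq:compare}, this proves \eqref{eq:onestep}.

Now put $\beta=(10L_0\sqrt r)^{-1}$, $\phi(s)=\min(e^{\beta s},e^{\ell^2})$ and $f(y)=\beta^2\int(y-s)_+\phi(s)\,ds$. Then $f(0)=1$ and $f\ge\phi$. Integrating \eqref{eq:onestep} against $\beta^2\phi(s)\,ds$, we find for $1\le j\le r$ that, up to a negligible error,
\[
\E f(\Delta_j)-\E f(\Delta_{j-1})\le2e^{\beta L_0}\beta^2L_0^2\,\E\phi(\Delta_j)\le\frac{1}{40r}\E f(\Delta_j).
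\]
Thus $\E f(\Delta_r)\le2$, and $\Prob(\Delta_r\ge\ell^2/\beta)\le2e^{-\ell^2}$. Since $\E(-\Delta_r-s)_+=G_r(-s)-s$, the same argument applies to $-\Delta_r$.
\end{proof}

As a consequence, rays have no large overhangs, whatever the limit shape is.

\begin{lemma}[rays move forward]\label{Lem:forward}
There is $L_1$ such that for $N\le n^8$ and $|j|\le n^3$, w.o.p.\ any two vertices $u,v$ on a ray from $[0,j]$ in $S(0,N)$ satisfy $|u-v|\le L_1(1+|\lambda(u)-\lambda(v)|)$.
\end{lemma}
\begin{proof}
Let $t\le t'$ be the levels of the two vertices. Let $w$ be the first vertex of the ray at level $t$, and $w'$ its last vertex at level $t'$. The part $p$ of the ray from $w$ to $w'$ contains $u$ and $v$. The part after $w'$ has reward at most $\Phi_{t',N}(w'_2)$. A competing path leaves the ray at $w$ and walks in direction $e_1$ to level $t'$. So \eqref{eq:concat} and Lemma~\ref{Lem:upper} give, w.o.p.,
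\[
R(p)\ge-Cb(t'-t)+\Phi_{t',N}(w_2)-\Phi_{t',N}(w'_2)\ge-Cb(t'-t)-L\sqrt{|p|}.
\]
Comparing with \eqref{eq:long}, we get $|p|\le L(1+t'-t)$.
\end{proof}

Let $\cM_r$ be the event that some ray from $[0,0]$ and some ray from $[0,r]$ in $S(0,N)$ end at the same vertex. We bound its probability by a change of measure that only affects the territory of a single source.

\begin{lemma}[coalescence]\label{Lem:merge}
For $n/2\le N\le n^8$ and $r\ge1$, we have $\Prob(\cM_r^c)\le Lr/\sqrt N$.
\end{lemma}
\begin{proof}
We may assume $r\le\sqrt N$. Put $H=n^9$ and explore the part of $S(0,N)$ with heights in $[-2H,2H]$. As sources take all its vertices $v$ at level $N$, with starting times $-\rho\cdot v$. We identify colours with sources. On $\cG$, for $u=[0,j]$ with $|j|\le3H/2$, the reversed forest path to $u$ is a ray and $\tau(u)=-\rho\cdot u-\Phi_N(j)$.

Say that $v$ \emph{survives} if some $[0,j]$ with $|j|\le H$ has colour $v$. Put $Q=\lceil N^{3/2}\rceil$ and $k=\lfloor\sqrt N/L\rfloor$, where this $L$ is chosen large below. Say that $v$ is \emph{big} if at least $Q$ edges, or at least $k$ vertices at level $0$, have colour $v$. The number of big sources is at most $CHN/Q+CH/k\le LH/\sqrt N$. We will show that, up to a negligible error,
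\begin{equation}\label{eq:big}
\Prob(v\text{ survives})\le e^2\,\Prob(v\text{ is big}).
\end{equation}
This suffices. By planarity, the vertices of one colour at level $0$ form an interval. So the number of $j\in[-H,H-r]$ for which $[0,j]$ and $[0,j+r]$ have different colours is at most $r$ times the number of surviving sources. Taking expectations and using translation invariance gives the lemma.

To prove \eqref{eq:big}, put $\eps=(\ell\sqrt Q)^{-1}$. Obtain $\omega^-\le\omega$ by replacing the weight of each slow edge, independently with probability $\eps$, by an independent weight conditioned to be fast. The law of $\omega_e^-$ has density $1+\eps\chi$ with respect to that of $\omega_e$, where $|\chi|\le C$ and $\E\chi(\omega_e)=0$. Run the exploration, using $\omega^-$ for the first $Q$ edges of colour $v$ and $\omega$ for all other edges. Call the resulting environment $\omega^*$. Its law has density $Z=\prod(1+\eps\chi(\omega^*_e))$ with respect to the law of $\omega$, where the product runs over these at most $Q$ edges. Given the past, each $\chi(\omega_e^*)$ in the product has mean at most $C\eps$. By Azuma's inequality, w.o.p.\ $\log Z\le C\eps^2Q+\eps\ell\sqrt Q\le2$. Hence for every event $B$,
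\begin{equation}\label{eq:tilt}
\Prob(\omega^*\in B)\le e^2\,\Prob(\omega\in B)+e^{-c\ell^2}.
\end{equation}
In particular, $\cG$ and the conclusion of Lemma~\ref{Lem:upper} hold w.o.p.\ in $\omega^*$.

Suppose that $v$ survives in $\omega$, and let $\gamma$ be the forest path from $v$ to a vertex $[0,j]$ with $|j|\le H$. We show that, outside an event of negligible probability, $v$ is big in $\omega^*$. We may assume that fewer than $Q$ edges have colour $v$ in $\omega^*$, so that all of them use $\omega^-$. Forest paths of the other colours use the weights $\omega$. Therefore
\begin{equation}\label{eq:key}
\text{a vertex whose key is not larger in $\omega^*$ than in $\omega$ has colour $v$ in $\omega^*$, or the same key in both.}
\end{equation}
For $w\in\gamma$, let $g(w)$ be the sum of $\omega_e-\omega_e^-$ along $\gamma$ up to $w$. We claim that the key of $w$ in $\omega^*$ is at most $(\tau(w)-g(w),v)$. By \eqref{eq:key}, this implies that $w$ has colour $v$ in $\omega^*$. The claim is clear at $v$. If it holds at $w$, then the next vertex of $\gamma$ is either visited before $w$, or joined to $w$ by an edge of colour $v$. In both cases the claim holds at that vertex too.

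On $\cG$, the path $\gamma$ has at least $cN$ slow edges. So by Chernoff's bound, w.o.p.\ $g([0,j])\ge c\eps N\ge cN^{1/4}/\ell$. Thus $\Phi_N(j)$ is larger in $\omega^*$ than in $\omega$ by at least this amount. Apply Lemma~\ref{Lem:upper} in both environments. If the power $L$ in the definition of $k$ is large, it shows that $\Phi_N(j')$ is strictly larger in $\omega^*$ for all $|j'-j|\le k$. By \eqref{eq:key}, all these $[0,j']$ have colour $v$ in $\omega^*$, so $v$ is big. Now \eqref{eq:tilt} gives \eqref{eq:big}.
\end{proof}

The last lemma is the main estimate. This time we move the sources apart.

\begin{lemma}[increments are at least diffusive]\label{Lem:lower}
For $n^5\le N\le n^8$, $0\le r\le n^2$ and $s\in\R$, we have $\E|\Delta_r-s|\ge\sqrt r/L-L$.
\end{lemma}
\begin{proof}
Put $m=2\lceil\ell^3\rceil$ and $k=\lceil(L_1+1)(m+3)\rceil+1$. Let $k\le r\le n^2$ and $|s|\le n^3$, and shift blue by $kz$. Let $\cA$ consist of $o$ and the endpoints of the red destinations used so far. Let $\cA'$ consist of $o'+kz$ and the endpoints of the blue ones. We copy an edge if and only if this keeps the distance between $\cA$ and $\cA'$ larger than $m$.

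\emph{Step 1: w.o.p.\ $M'\ge M$.} Suppose that the winning path $\gamma$ is blue and that one of its edges, read at $v$, is not copied. Then some $u$, which is either $o$ or a red vertex, satisfies $|u-v-kz|\le m+2$. On the event of Lemma~\ref{Lem:forward}, $u$ is higher than all vertices of $\gamma$ at its level, while $o$ is lower than all vertices of $\gamma$ at level $0$. So $u\ne o$. Since $\gamma$ crosses the strip, planarity forces the red forest path from $o$ to $u$ to meet $\gamma$. This is impossible, because $\gamma$ is blue. The case of a red winning path is symmetric.

\emph{Step 2: the fresh edges give a gain.} Condition on $\omega$. This fixes $M$, the final sets $\cA$ and $\cA'$, the set of fresh edges and the copied weights. The fresh weights remain i.i.d. A \emph{candidate} is a self-avoiding path in the strip, from $o$ or $o'+kz$ to level $N$, that contains $m/2$ consecutive fresh edges. If there are candidates, let $p$ be the first one, in a fixed enumeration, that has maximal value in $\omega'$. Let $F$ be its first run of $m/2$ consecutive fresh edges. Let $B$ be the event that $p$ exists, that its value is at least $M-\delta$, and that $F$ contains an edge which is slow in $\omega'$.

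Suppose that $B$ occurs and that $e\in F$ is slow. Resample $\omega'_e$, and suppose that it becomes fast. The value of $p$ increases by at least $2\delta$, and no other candidate gains more. So $p$ and $F$ are unchanged, and now $M'\ge M+\delta$. Resampling preserves the conditional law of $\omega'$, whence
\[
c\,\Prob(B,\ e\in F,\ e\text{ slow})\le\Prob(e\in F,\ M'\ge M+\delta).
\]
Summing over $e$ gives $c\,\Prob(B)\le m\,\Prob(M'\ge M+\delta)$.

Next, suppose that $\omega'$ satisfies $\cM_{r+k}$ and $|\Delta_{r+k}-s|\le\delta$. The two rays with a common endpoint have values at least $M'-\delta$, and together they form a path from $\cA$ to $\cA'$. This path has a piece that joins $\cA$ to $\cA'$ and has no interior vertex in either set. The piece has more than $m$ edges, and all of them are fresh. So one of the two rays is a candidate. If also $M'\ge M$ and $\omega'\in\cG$, then $B$ occurs. By Step 1, \eqref{eq:compare} and Lemma~\ref{Lem:move}, up to a negligible error,
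\begin{equation}\label{eq:gain}
G_{r+k}(s)-G_r(s)\ge\frac1L\,\Prob\bigl(\cM_{r+k},\ |\Delta_{r+k}-s|\le\delta\bigr).
\end{equation}

\emph{Step 3: integration.} Both sides of \eqref{eq:gain} vanish for $|s|>n^3$. Since the increments have mean zero, the integral of the left side over $s$ is $\frac12(\E\Delta_{r+k}^2-\E\Delta_r^2)$. The integral of the right side is $2\delta\,\Prob(\cM_{r+k})/L$, and $\Prob(\cM_{r+k})\ge1/2$ by Lemma~\ref{Lem:merge}. Iterating, we obtain $\E\Delta_r^2\ge r/L$ for $2k\le r\le n^2$. By Lemma~\ref{Lem:upper}, $\E\Delta_r^2\le L\sqrt r\,\E|\Delta_r|$ up to a negligible error. So $\E|\Delta_r|\ge\sqrt r/L$ in this range. Finally, for every $s$,
\[
\E|\Delta_r-s|\ge\max(|s|,\E|\Delta_r|-|s|)\ge\tfrac12\E|\Delta_r| .
\]
For $r<2k$ the statement is trivial.
\end{proof}

\section{Proof of main result}

We keep the truncation and an admissible $\rho$. A \emph{strategy of duration $t$} is a path $p$ in $S(0,t)$ from $0$ to level $t$, chosen as a function of the weights in $S(0,t)$, with $R(p)\ge-n^{3/2}$. Its \emph{cost} is $-\E R(p)$. For example, the ray from $0$ in $S(0,t)$, $t\le n$, is a strategy. Its cost $-\psi(t)\ge0$ is the smallest possible. The first claim says that cheap strategies end close to each other.

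\medskip
\textbf{Claim 1:} \emph{If two strategies $p_1,p_2$ of duration $1\le t\le n$ end at heights $\xi_1,\xi_2$, then}
\[
\E\sqrt{|\xi_1-\xi_2|}\le L\bigl(1-\E R(p_1)-\E R(p_2)\bigr).
\]
\begin{proof}
By \eqref{eq:psi}, the increments $\psi(N+t)-\psi(N)$ for $N=n^5+it$, $0\le i<n^6$, sum to at most $Ln^5$. So for one of these $N$,
\begin{equation}\label{eq:N}
\psi(N+t)\le\psi(N)+1 .
\end{equation}
Put $Y_i=R(p_i)+\Phi_{t,N+t}(\xi_i)$. By \eqref{eq:concat},
\[
\Phi_{N+t}(0)\ge\max(Y_1,Y_2)=\tfrac12(Y_1+Y_2)+\tfrac12|Y_1-Y_2| .
\]
The function $\Phi_{t,N+t}$ has the law of $\Phi_N$ and is independent of the two strategies. Taking expectations and using \eqref{eq:N}, we get $\E|Y_1-Y_2|\le2-\E R(p_1)-\E R(p_2)$. By \eqref{eq:long}, w.o.p.\ $|\xi_1-\xi_2|\le n^2$. Conditioning on the weights in $S(0,t)$ and applying Lemma~\ref{Lem:lower} gives $\E|Y_1-Y_2|\ge\E\sqrt{|\xi_1-\xi_2|}/L-L$.
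\end{proof}

For a vertex $x=[t,h]$ with $t\ge2$ and $|x|\le n$, put
\[
d(x)=\E T(0,x)-\rho\cdot x=D(x)+\bigl(\mu(x)-\rho\cdot x\bigr)\ge0 .
\]
Let $p_x$ be the best path from $0$ to $x$ in $S(0,t)$. It is a strategy of duration $t$.

\medskip
\textbf{Claim 2:} \emph{The cost of $p_x$ is at most $L(1+d(x))$.}
\begin{proof}
Let $\gamma$ be a geodesic from $0$ to $x$ in the whole plane. Let $v$ be its first vertex at level $t$, and $u$ its last vertex at level $0$ before $v$. The part $p$ from $u$ to $v$ lies in $S(0,t)$. Each of the other two parts begins and ends at the same level. If together they have $J$ edges, then \eqref{eq:long} gives $R(\gamma)\le R(p)-cJ+L$ w.o.p. Take $N$ as in \eqref{eq:N}. By \eqref{eq:concat} and Lemma~\ref{Lem:upper}, w.o.p.
\[
R(p)\le\Phi_{N+t}(u_2)-\Phi_{t,N+t}(v_2)\le\Phi_{N+t}(0)-\Phi_{t,N+t}(h)+L\sqrt J .
\]
We have $L\sqrt J\le cJ/2+CL^2$ and $\E R(\gamma)=-d(x)$. Taking expectations therefore gives $\E J\le L(1+d(x))$. Join $0$ to $u$ and $v$ to $x$ inside the strip. This shows that w.o.p.\ $R(p_x)\ge R(p)-Cb(J+1)\ge R(\gamma)-L(J+1)$.
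\end{proof}

\begin{proof}[Proof of \textup{(a)}]
By lattice symmetry we may assume $x_1\ge x_2\ge0$. Let $n=|x|$ be large and choose an admissible $\rho$ with $\rho\cdot x=\mu(x)$. Then $d(x)=D(x)$, and $x=[t,h]$ with $n/2\le t\le n$.

By Lemma~\ref{Lem:merge} with $N=t$, we have $\Prob(\cM_r)\ge1/2$ for some $r\ge\sqrt n/L$. On $\cM_r$, the common endpoint has a height that differs by at least $r/2$ from $h$ or from $h+r$. By translation invariance, with probability at least $1/4$ some ray from $0$ ends at a height at least $r/2$ away from $h$. As a strategy, take a ray from $0$ whose end height is farthest from $h$. Its cost is at most that of $p_x$. Claims 1 and 2 now give
\[
\tfrac14\sqrt{r/2}\le L(1+D(x)).
\]
So $D(x)\ge n^{1/4}/L$. By Lemma~\ref{Lem:trunc}, the same bound holds for the untruncated weights. For these weights $D(x)\ge D(kx)/k$ by subadditivity, so $D(x)>0$ for every $x\ne0$. Adjusting $c$ covers the finitely many remaining $x$.
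\end{proof}

For the cube root bound we compare two points, which need not lie at the same level.

\medskip
\textbf{Claim 3:} \emph{Let $x=[t,h]$ and $x'=[t',h']$ satisfy $2\le t\le t'$ and $|x|,|x'|\le n$. Then}
\[
\sqrt{|h-th'/t'|}\le L\bigl(1+d(x)+d(x')\bigr).
\]
\begin{proof}
Write $K=1+d(x)+d(x')$. Let $0\le q\le t'$ and split $p_{x'}$ at its first and last visits to level $q$. The first part has reward at most $\Phi_q(0)$. By \eqref{eq:long}, w.o.p.\ the middle part has reward at most $L$. By the symmetry $u\mapsto x'-u$, the expected reward of the last part is at most $\psi(t'-q)\le0$. So Claim 2 gives
\[
-\psi(q)\le LK\qquad(0\le q\le t').
\]

Let $\xi_q$ be the end height of the ray from $0$ in $S(0,q)$, and let $m(q)$ be a median of $\xi_q$. Given nonnegative integers with $q_1+q_2+q_3=t'$, concatenate rays in three consecutive strips of widths $q_1,q_2,q_3$. This is a strategy of cost at most $LK$. Its end height is a sum of three independent variables with the laws of $\xi_{q_1},\xi_{q_2},\xi_{q_3}$. With probability at least $1/8$ all three are at least their medians, and with probability at least $1/8$ all three are at most their medians. Compare this strategy with $p_{x'}$ by Claim 1. For $f(q)=m(q)-qh'/t'$ we obtain
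\[
|f(q_1)+f(q_2)+f(q_3)|\le W:=LK^2 .
\]
Let $F=\max|f|$. For $q\le t'/2$, the triple $(q,q,t'-2q)$ gives $|f(q)|\le(W+F)/2$. For $q>t'/2$, the triple $(q,t'-q,0)$ and $f(0)=0$ then give $|f(q)|\le(3W+F)/2$. Hence $F\le3W$, and in particular $|m(t)-th'/t'|\le LK^2$. Finally, Claim 1 for $p_x$ and the ray in $S(0,t)$ gives $|m(t)-h|\le LK^2$.
\end{proof}

\begin{proof}[Proof of \textup{(c)}]
By symmetry it suffices to cover the slopes $\sigma=x_2/x_1\in[0,1]$ of the points in the first octant. Call such a point \emph{bad} if $n/2\le|x|\le n$ and $D(x)\le2U$. By Lemma~\ref{Lem:trunc}, this includes all points that the theorem refers to. For each bad $x$, fix an admissible $\rho$ with $\rho\cdot x=\mu(x)$.

Let $x,x'$ be bad, with slopes $\sigma<\sigma'$ and vectors $\rho,\rho'$. Since $(\rho'-\rho)\cdot x\le0$,
\[
0\le\mu(x')-\rho\cdot x'=(\rho'-\rho)\cdot x'\le x_1'(\sigma'-\sigma)(\rho_2'-\rho_2).
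\]
In particular $\rho_2\le\rho_2'$. Use the coordinates attached to $\rho$. Both points have level at least $n/4$, and the ratio of height to level is the slope $\sigma$ itself or $\sigma/(1+\sigma)$, depending on $z$. So Claim 3 gives
\[
\sqrt{n(\sigma'-\sigma)}\le L_2\bigl(U+n(\sigma'-\sigma)(\rho_2'-\rho_2)\bigr).
\]
If $\sigma'-\sigma\ge4L_2^2U^2/n$, the term $L_2U$ is at most half of the left side, and it follows that
\begin{equation}\label{eq:gap}
1\le L\,\bigl(n(\sigma'-\sigma)\bigr)^{1/3}(\rho_2'-\rho_2)^{2/3}.
\end{equation}
Take a maximal family of bad points whose slopes are separated by at least $4L_2^2U^2/n$, and order it by slope. Sum \eqref{eq:gap} over consecutive pairs. The increments of $\sigma$ add up to at most $1$, and those of $\rho_2$ to at most $C$. By H\"older's inequality the family has at most $Ln^{1/3}$ members. By maximality, the slope of every bad point is within $4L_2^2U^2/n$ of the slope of a member.
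\end{proof}

\begin{proof}[Proof of \textup{(b)}]
Let $C$ be a constant for which (c) holds. Apply (c) with $n=2^j$ and $U=n^{1/3}(\log n)^{-C-1}$. The arcs have total length $O(j^{-2})$, and each has length at least $1/n$. So their sectors contain only a fraction $O(j^{-2})$ of the lattice points with $n/2\le|x|\le n$. This proves the density statement.

If $x=\lfloor r\theta\rfloor$ lies in this annulus, its direction is within $O(1/n)$ of $\theta$. After enlarging each arc by this amount, the total length is still $O(j^{-2})$. By Borel--Cantelli, almost every $\theta$ lies in only finitely many of the enlarged arcs. This gives (b) with $C+2$ in place of $C$.
\end{proof}

\end{document}
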